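\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\HH}{\mathbb H}
\newcommand{\WW}{\mathbb W}\newcommand{\EE}{\mathbb E}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}\newcommand{\cR}{\mathcal R}
\newcommand{\la}{\lambda}\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}\newcommand{\pp}{\mathbf p}
\newcommand{\kk}{\mathbf k}\newcommand{\yy}{\mathsf y}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\begin{document}
\title{Tunneling and the L\"uscher term for the $\phi^4_3$-Hamiltonian}
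\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the double well $\phi^4$-Hamiltonian in $2+1$ dimensions on a large flat torus, with Planck's constant small but fixed. We determine the precise asymptotics of the gap between the two lowest eigenvalues. On a torus of area $A$ and modulus $\om$, the gap is asymptotic to $\sqrt{2\tau/\pi}\,e^{-\tau A}(\Im\om)^{-1/2}|\eta(\om)|^{-2}$, where $\tau$ is the domain wall tension and $\eta$ is Dedekind's function. We also prove that a wall wrapped on a circle of length $L$ has energy $\tau L-\pi/(6L)+o(1/L)$, and that its low-lying levels are those of a free massless boson. The tension is given by the Agmon distance and an explicit one-loop correction, up to an error which vanishes in the semi-classical limit. Semi-classical analysis is used only at an initial scale. Larger scales are reached by a rigidity theorem for modular invariant partition functions with integer multiplicities.
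\end{abstract}

\section{Introduction}

For a Schr\"odinger operator with a symmetric double well, the gap between the two lowest eigenvalues is exponentially small in $\la=1/\hbar$, and the rate is the Agmon distance between the wells \cite{hs,simon}. Aida \cite{aida} proved the corresponding upper bound for spatially cut-off $P(\phi)_2$-Hamiltonians and raised the problem of precise asymptotics. A field theory has a second large parameter, the volume. The question studied in physics is how the gap behaves in a large volume when $\hbar$ is fixed \cite{pf,bz,munster}.

A tunneling event is a domain wall which spans space. In $2+1$ dimensions this wall is a surface with massless fluctuations on every scale. They are expected to be described by a free boson. This predicts a universal prefactor in the gap, and a universal $1/L$ correction to the energy of a wall of length $L$, called the L\"uscher term \cite{luscher}. We prove both predictions for the continuum $\phi^4_3$ model at every sufficiently small $\hbar$.

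The paper is arranged as follows. Section 2 contains the results. In Section 3 we introduce the partition functions on flat three-dimensional tori and prove the tunneling formula when the size of the torus is a small power of $\la$. The error of this calculation grows with the volume, so it serves only as an initial condition.

In Section 4 we prove the rigidity theorem. It concerns a family of torus partition functions, indexed by a length scale, which is modular invariant and has integer multiplicities. If the family is close to the free boson at all small scales, then it is exactly the free boson. After linearization this reduces to the absence of modular forms of low weight. The difficulty is that high levels are not controlled linearly, and that the family need not vary slowly with the scale.

In Section 5 we show that scaling limits of the gap are such families. Here Euclidean invariance is essential: tilting the wall shows that the gap, multiplied by an explicit factor, is a trace. The main theorems follow by compactness. The ultraviolet estimates are proved in Section 6.

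\section{Statement of main results}

The classical action is $S(u)=\int\{\frac12|\nabla u|^2+\frac12(u^2-1)^2\}$. The mass at the wells $\pm1$ is $2$. The lattices which define the tori of the field theory are assumed to have no non-zero vector shorter than $2$.

\begin{defin}
Let $\Lambda\subset\RR^2$ be a lattice and $\chi:\Lambda\to\{\pm1\}$ a character. Let $H_0=d\Gamma((4-\Delta)^{1/2})$ be the free Hamiltonian of a real field with $\phi(x+a)=\chi(a)\phi(x)$, $a\in\Lambda$. Fix a smooth non-increasing function $\vartheta$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\phi_N=\vartheta(|\nabla|/N)\phi$. Let $G_N$ be the function on $\RR^3$ with Fourier transform $\vartheta(|p_\perp|/N)^2/(4+|p|^2)$, where $p_\perp\in\RR^2$ is the spatial momentum. With $g=1/\la$, we define
\begin{gather}
H_N=H_0+\int_{\RR^2/\Lambda}\Big(\frac g2:\phi_N^4:+(\alpha_N-3):\phi_N^2:+\frac\la2+\beta_N\Big)dx,\label{HN}\\
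\alpha_N=12g^2\!\int G_N^3,\qquad
\beta_N=3g^2\!\int G_N^4-36g^3\!\iint G_N(x)^2G_N(y)^2G_N(x-y)^2dxdy.\nonumber
\end{gather}
Wick powers are taken with variance $G_N(0)$.
\end{defin}

These are the usual counterterms, and they do not depend on $(\Lambda,\chi)$. The operator $H_N$ commutes with the momentum $P$ and with the parity $\sigma:\phi\mapsto-\phi$. By Proposition \ref{Z}, the joint spectrum converges as $N\to\infty$. We call the limiting eigenvalues $E_1\le E_2\le\cdots$ the \emph{levels} of $(\Lambda,\chi)$. The character is trivial unless it is mentioned.

For $L>0$ and $\om=x+iy$ in the upper half plane $\HH$, let $\cG(L,\om)=E_2-E_1$ be the gap for $\Lambda=L(\ZZ+\om\ZZ)$. Put
\[
\tau_0=\frac43,\qquad\tau_1=-\frac3{8\pi}(4-\log3).
\]
The Agmon distance between the wells is $\tau_0$ times the area.

\begin{thm}\label{main1}
There exist $\la_0,\kappa>0$, and for each $\la\ge\la_0$ a number $\tau=\tau(\la)$, such that
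\begin{equation}\label{gapformula}
\cG(L,\om)=\sqrt{\frac{2\tau}\pi}\;\frac{e^{-\tau L^2y}}{\sqrt y\,|\eta(\om)|^2}\,(1+o(1))\qquad(L\to\infty).
\end{equation}
The convergence is uniform for $\om$ in compact sets and $\la_0\le\la\le L^{1/\kappa}$. Moreover,
\[
\tau(\la)=\tau_0\la+\tau_1+O(\la^{-\kappa}).
\]
\end{thm}

On the square torus the prefactor is $4\Gamma(\frac34)\Gamma(\frac14)^{-1}\sqrt\tau$. M\"unster \cite{munster} found this value by a one-loop calculation. The theorem shows that it is exact at fixed $\hbar$ when $\tau$ is the true tension.

The second result concerns a wall forced by an antiperiodic boundary condition. Let $p(n)$ be the number of partitions of $n$.

\begin{thm}\label{main2}
Fix $\la\ge\la_0$ and $K\ge5$. Let $\Lambda=L\ZZ\times T\ZZ$ with $L^5\le T\le L^K$, and let the field be antiperiodic in the second direction only. Consider the levels with zero momentum in that direction, measured from the lowest periodic level. As $L\to\infty$, the lowest one is
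\[
\tau L-\frac\pi{6L}+o(1/L).
\]
More generally, in every window $(-\infty,\tau L+C/L]$ whose end avoids the values below, these levels are
\[
\tau L+\frac{2\pi}L\Big(n+n'-\frac1{12}\Big)+o(1/L),\qquad n,n'\ge0,
\]
with momentum $2\pi(n-n')/L$ along the wall and multiplicity $p(n)p(n')$.
\end{thm}

Both theorems rest on the following result, which does not refer to a model.

\begin{defin}
A \emph{modular family} is a continuous function $F$ on $(0,\infty)\times\HH$ with the following properties.

\noindent{\rm(F1)} For each $L$ there are $\ep_n(L)\in\RR$ and $j_n(L)\in\ZZ$ such that $F(L,\om)=\sum_ne^{-2\pi y\ep_n+2\pi ixj_n}$, and the series converges absolutely on $\HH$.

\noindent{\rm(F2)} $LF(L,\om)$ depends only on the lattice $L(\ZZ+\om\ZZ)$ up to rotation.

\noindent An example is $F_0(\om)=|\eta(\om)|^{-2}$. We say that $F$ is \emph{$\ep$-close at $L$} if, for some $\beta\in\RR$, $|e^{\beta y}F(L,\om)-F_0(\om)|\le\ep$ whenever $1/2\le y\le2$.
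\end{defin}

\begin{thm}\label{rigid}
There exists $\ep_0>0$ such that every modular family which is $\ep_0$-close at all $L\le1$ is equal to $e^{-\beta L^2y}F_0(\om)$ for a constant $\beta$.
\end{thm}

We end with remarks on earlier work. The $\phi^4_3$ model was constructed by Glimm and Jaffe \cite{gj}. Barashkov and Gunaratnam \cite{bgu} constructed its Hamiltonian on the torus; we use only limits of cut-off eigenvalues. Low temperature large deviation estimates are proved in \cite{cgw,km}. Borgs and Imbrie \cite{bi} determined the gap for rigid interfaces and for one-dimensional interfaces. Laslier and Lubetzky \cite{ll} recently obtained the Gaussian free field as a limit of three-dimensional Ising interfaces. We know of no earlier proof of \eqref{gapformula}, or of the L\"uscher term, in an interacting relativistic field theory.

That Euclidean and modular invariance constrain the spectrum of a string is known in physics, within an assumed effective expansion \cite{lw,bcf}. The use of mapping class group relations in Lemma \ref{linear} is in the spirit of \cite{vafa}. Proposition \ref{bulk} uses the purity bootstrap from the recent proof of the Haldane gap; see \cite{grover} for an account which includes higher dimensions and near degeneracy. Section 6 adapts the variational method of Barashkov and Gubinelli \cite{bg}. Our proof gives no rate in \eqref{gapformula}.

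\section{Preliminaries}

\subsection{Partition functions}

Let $X=\RR^3/\Gamma$ be a flat torus, $\chi:\Gamma\to\{\pm1\}$ a character, and $D=2+\operatorname{diam}X$. Let $\mu$ be the Gaussian measure on $\chi$-periodic fields with covariance $G=(4-\Delta)^{-1}$. The free partition function is defined by
\[
\log\cZ^0=\frac{|X|}2\sum_{a\in\Gamma\setminus0}\chi(a)\int_0^\infty(4\pi t)^{-3/2}e^{-4t-|a|^2/4t}\frac{dt}t.
\]
A \emph{cut-off} is a function $\rho(p)=\vartheta(|p_\perp|/N)\vartheta(|p_\parallel|/N')$, where $N\le N'\le\infty$ and the axis is arbitrary. Let $V_\rho$ be the integral over $X$ of the density in \eqref{HN}, with $\rho$ in place of the spatial cut-off.

Suppose that $\Gamma=\Lambda+\ZZ(a,t)$ with $\Lambda\subset\RR^2\times\{0\}$. We call $\Lambda$ a \emph{face} and $t$ the \emph{height}. The terms of $\log\cZ^0$ indexed by $\Lambda$ give $-t$ times the free Casimir energy. From now on we add this constant to $H_N$. It is exponentially small in the situations of Section 2 and does not affect the theorems. The next two propositions are proved in Section 6.

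\begin{pro}\label{Z}
Let $\la\ge1$. The limit $\cZ(\Gamma,\chi)=\lim_{N\to\infty}\cZ^0\int e^{-V_\rho}d\mu$ exists, is positive, and does not depend on the axis or on $N'$. In particular it is invariant under $O(3)$. The joint spectrum of $(H_N,P,\sigma)$ converges to a list $(E_n,P_n,\sigma_n)$. For every face of height $t>2$,
\begin{equation}\label{trace}
\cZ(\Gamma,\chi)=\sum_ne^{-tE_n+ia\cdot P_n}\sigma_n^{\,\epsilon},\qquad\text{where }\chi((a,t))=(-1)^\epsilon.
\end{equation}
\end{pro}

When $a=0$ we write $\cZ_+(t)$ and $\cZ_-(t)$ for $\epsilon=0$ and $1$. We shall often use the following consequences of \eqref{trace}:
\begin{equation}\label{mono}
\cZ(\Gamma,\chi)\le\cZ_+(t),\qquad\log\cZ_+\text{ is convex},\qquad\cZ_+(t)\le\cZ_+(t')^{t/t'}\quad(t\ge t').
\end{equation}

Let $\Pi_0$ be the projection onto the modes $|p|_\infty<2$, let $d\le D^C$ be its rank, and put $\Pi^\perp=1-\Pi_0$. The action $S$ is uniformly convex on each affine space $\{\Pi_0u=\xi\}$. Let $k_\xi$ be its minimizer there, and put $v_\xi=3(k_\xi^2-1)$. If $\|\xi\|_2\le D^{C_1}$, elliptic regularity and the implicit function theorem bound $k_\xi$ and its first three $\xi$-derivatives in $H^4$ by a power of $D$. Writing $G(\cdot)$ also for the Green function on $\RR^3$, put
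\[
r=\sum_{a\ne0}\chi(a)G(a)-\frac{\tr\Pi_0G}{|X|},\qquad
\mathcal A(\xi)=r\int v_\xi+\frac12\log\det{}_2\big(1+2G^{1/2}\Pi^\perp v_\xi\Pi^\perp G^{1/2}\big).
\]

\begin{pro}\label{eff}
Let $p_\rho(\xi)$ be the density of $\xi=\la^{-1/2}\Pi_0\phi$ under the measure $e^{-V_\rho}d\mu$.

\noindent$(1)$ $p_\rho(\xi)\le\exp(\la D^C-\la\|\xi\|_2^2)$.

\noindent$(2)$ Given $C_1$, there is $C$ such that, for $\|\xi\|_2\le D^{C_1}$, $\la\ge D^C$ and all large $N$,
\[
p_\rho(\xi)=\Big(\frac\la{2\pi}\Big)^{d/2}\det(G|_{\operatorname{Ran}\Pi_0})^{-1/2}\exp\big(-\la S(k_\xi)-\mathcal A(\xi)+O(\la^{-1/4}D^C)\big).
\]

\noindent$(3)$ Under the same assumptions, if $\|f\|_2\le1$, the conditional expectation given $\xi$ of the function $\exp(c\langle\rho\phi-\sqrt\la k_\xi,f\rangle^2)$ is at most $\exp D^C$. Here $c>0$ is absolute.
\end{pro}

\subsection{The instanton}

\begin{lem}\label{classical}
Let $X=\Sigma\times\RR/T\ZZ$, where $\Sigma=\RR^2/\Lambda$ has area $A$ and $T$ is large.

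\noindent$(1)$ For fields antiperiodic in $t$, $\min S=A(\tau_0+O(e^{-cT}))$. The minimum is attained at a function $\kk(t)$ which is $O(e^{-cT})$-close to $\tanh$ in $H^1(-T/2,T/2)$. If $S(u)\le\min S+\ep$ with $Ae^{-cT}\le\ep\le D^{-C}$, then $\|u-\kk(\cdot-\theta)\|_2^2\le D^C\ep$ for some $\theta$. For periodic fields the last statement holds with the minimizers $\pm1$.

\noindent$(2)$ Let $T\ge C(\operatorname{diam}\Sigma)^2$. If $u$ is periodic and $S(u)<A(2\tau_0-e^{-cT})$, then the means of $u$ over the four quarters of the time circle have a common sign and modulus at least $1/2$.
\end{lem}

\begin{proof}
Let $S_1$ be the action in one dimension. If $u$ goes from $-1$ to $1$ on $\RR$, then $S_1(u)-\tau_0=\frac12\|u'-1+u^2\|_2^2$. Choose $\theta$ with $u(\theta)=0$, and put $k=\tanh(\cdot-\theta)$, $h=u-k$. Then $h(\theta)=0$ and $h'+2kh+h^2=u'-1+u^2$. The solution operator of $h'+2kh$ has a kernel bounded by $4e^{-2|t-t'|}$. Hence $\|h\|_{H^1}^2\le C(S_1(u)-\tau_0)$ when the right side is small.

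Let $u$ be antiperiodic with $e=S_1(u)-\tau_0\le c$, and put $w=\min|1-u^2|=O(T^{-1/2})$. Cut the circle where this minimum is attained, and extend $u$ to $\RR$ by exponential tails. This costs $O(w^2)$, so $\|h\|_{H^1}^2\le C(e+Cw^2)$. On half of the interval $1-k^2\le e^{-cT}$, and therefore $Tw^2\le C\|h\|_2^2+e^{-cT}$. It follows that $e\ge-e^{-cT}$ and $w^2+\|h\|^2_{H^1}\le C(|e|+e^{-cT})$. This proves (1) in one dimension.

If $u$ is periodic, $S_1(u)\le2\tau_0$ and the mean of $u$ lies in $[-0.99,0.99]$, then both sets $\{\pm u>0\}$ have length at least $cT$. Cut at the minimum of $|1-u^2|$ in each set. The same argument for the two arcs gives $S_1(u)\ge2\tau_0-e^{-cT}$.

In three dimensions $S(u)=\int_\Sigma S_1(u(x,\cdot))dx+\frac12\|\nabla_xu\|_2^2$, and (1) follows from Poincar\'e's inequality. For (2), suppose that the mean of $u$ lies in $[-0.98,0.98]$. By Poincar\'e's inequality, the set of $x$ where the time mean exceeds $0.99$ in modulus has area at most $\frac16\|\nabla_xu\|_2^2$. Then $S(u)\ge A(2\tau_0-e^{-cT})$, which is excluded. So we may assume that the mean exceeds $0.98$. The mean of $(u-1)_+$ is $O(T^{-1/2})$, and (2) follows.
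\end{proof}

\begin{pro}\label{laplace}
There is $\kappa_1>0$ with the following property. Fix $\kappa'>0$. Let $\Lambda$ have area $A$ and modulus $\om$. Suppose that $T$ and the shortest vector of $\Lambda$ are at least $\la^{\kappa'}$, and that $D\le\la^{\kappa_1}$. Then, uniformly as $\la\to\infty$,
\[
\cZ_+(T)=2+o(1),\qquad
\cZ_-(T)=T\sqrt{\frac{2\tau_0\la}\pi}\;\frac{e^{-(\tau_0\la+\tau_1)A}}{\sqrt y\,|\eta(\om)|^2}\,(1+o(1)).
\]
\end{pro}

\begin{proof}
We first study the Hessian $\mathcal H=-\Delta+4+2v$, where $v=3(\kk^2-1)$. On the antiperiodic circle put
\[
h_T(t)=\tr\big(e^{-t(4-\partial^2+2v)}-e^{-t(4-\partial^2)}+2tv\,e^{-t(4-\partial^2)}\big).
\]
On the line the potential $2v=-6\operatorname{sech}^2$ is reflectionless, and the trace is the well-known function
\[
h_\infty(t)=\operatorname{erf}(2\sqrt t)+e^{-3t}\operatorname{erf}(\sqrt t)-6\sqrt{t/\pi}\,e^{-4t}.
\]
The Feynman--Kac formula and Lemma \ref{classical} give $|h_T-h_\infty|\le t^{3/2}e^{-cT}$ for $t\le\sqrt T$. Taking $t=\sqrt T$, we see that $\kk'$ is the only zero mode on the circle and that the other eigenvalues exceed $2$. Thus $|h_T-h_\infty|\le Ct^{3/2}e^{-t-\sqrt T}$ for all $t$. The non-zero eigenvalues of $\mathcal H$ are at least $D^{-C}$.

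Let $\Theta(t)$ be the heat trace of $\Sigma$, and let $\det_2'=\lim_{\ep\downarrow0}\ep^{-1}\det_2(1+2v(4+\ep-\Delta)^{-1})$. Then
\[
\log\det{}_2'=-\int_0^\infty(\Theta h_T-1+e^{-t})\frac{dt}t.
\]
We may replace $h_T$ by $h_\infty$, and we split the integrand as
\[
\frac{Ah_\infty}{4\pi t}+\Big(\Theta-\frac A{4\pi t}\Big)(h_\infty-1)+\Big(\Theta-\frac A{4\pi t}-1+e^{-t}\Big).
\]
The first term contributes $2\tau_1A$, since
\[
\int_0^\infty h_\infty\frac{dt}{t^2}=4\sum_{n=1,2}\int_0^n\big(2-\sqrt{4-n^2+x^2}\big)dx=12-3\log3.
\]
The second contributes $o(1)$ by Poisson summation. The third gives the logarithm of the zeta-regularized determinant of $\Sigma$, which is $\log(Ay|\eta(\om)|^4)$ by Kronecker's limit formula \cite{ops}.

Now $\cZ^0=1+o(1)$, and we integrate $p_\rho$. By Proposition \ref{eff} (1), the region $\|\xi\|_2>D^{C_1}$ is negligible for large $C_1$. Consider the remaining points at distance more than $\la^{-2/5}$ from the circle $\{\Pi_0\kk(\cdot-\theta):\theta\in\RR/2T\ZZ\}$. By Lemma \ref{classical}, their relative contribution is at most $\exp(D^C\log\la-\la^{1/5}D^{-C})$. In the tube around the circle, the cubic Taylor remainder, the variation of $\mathcal A$ and the Jacobian give a relative error $O(\la^{-1/5}D^C)$. These errors vanish if $\kappa_1$ is small.

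The Hessian of $S(k_\xi)$ is the Schur complement of the high-mode block of $\mathcal H$. For $\mathcal H+\ep$, the small eigenvalue of this complement is asymptotic to $\ep\|\kk'\|_2^2/\|\Pi_0\kk'\|_2^2$. Also $r\int v=-\tr(\Pi_0Gv)+o(1)$. Hence the Gaussian integral combines with $\mathcal A$ to give
\[
\cZ_-(T)=2T\|\kk'\|_{L^2(X)}\Big(\frac\la{2\pi}\Big)^{1/2}(\det{}_2')^{-1/2}e^{-\la\tau_0A}(1+o(1)).
\]
Since $\|\kk'\|_2^2=\tau_0A(1+o(1))$, the second formula follows. In the periodic case $v=0$ at both minima, and each contributes $1+o(1)$.
\end{proof}

\subsection{The two lowest levels}

\begin{pro}\label{bulk}
Let $0<\kappa\le\kappa_1$. For all large $\la$ there is $f=f(\la)$ with the following property. Let $K\ge1$ and $\ell\ge\max(\la^{\kappa/4},C_K)$. Let $\Lambda$ be generated by $(a,0)$ and $(x,b)$, where $a,b\in[\ell,\ell^K]$. Then the levels $E_1,E_2$ have momentum zero and parities $+,-$, and
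\[
|E_i-fab|\le e^{-\sqrt\ell}\quad(i=1,2),\qquad
\sum_{n\ge3}e^{-t(E_n-fab)}\le e^{-t/\sqrt\ell}\quad(t\ge\ell).
\]
\end{pro}

\begin{proof}
Suppose that $\cZ_+(t)=2e^{-te}(1+O(\ep))$ and $\cZ_-(t)=O(\ep)e^{-te}$ for $t=\ell,2\ell$. Put $x_n=e^{-\ell(E_n-e)}$. In each parity sector, both $\sum x_n$ and $\sum x_n^2$ are $1+O(\ep)$. Since $\max x_n\ge\sum x_n^2/\sum x_n$, each sector has exactly one low level, and
\begin{equation}\label{pure}
|E_i-e|\le C\ep/\ell\quad(i=1,2),\qquad\sum_{n\ge3}e^{-t(E_n-e)}\le(C\ep)^{t/\ell}\quad(t\ge\ell).
\end{equation}
The low levels have momentum zero because of the symmetry $P\mapsto-P$.

Say that a rectangular torus $X$ is $(\ep,f)$-regular if its periodic partition function satisfies $|\log(\cZ/2)+f|X||\le\ep$, and the three partition functions with one antiperiodic direction are at most $\ep e^{-f|X|}$. Suppose this holds whenever the sides lie in $[\ell,2\ell]$. We enlarge the sides one at a time. We use \eqref{pure} in the direction being enlarged, and \eqref{mono} for the twists in the other directions. This shows that tori with sides in $[\ell,R\ell]$ are $(CR^3\ep,f)$-regular, provided $R^3\ep$ is small.

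For sides in $[2\ell,4\ell]$ there is an improvement. By \eqref{mono}, the twisted functions are at most $C\ep^2e^{-f|X|}$. By \eqref{pure}, $\log(\cZ/2)=-t(E_1+E_2)/2+O(\ep^2)$ as a function of any one side $t$. So $|X|^{-1}\log(\cZ/2)$ varies by $O(\ep^2/\ell^3)$. These tori are therefore $(C\ep^2,f')$-regular for some $f'=f+O(\ep/\ell^3)$.

By Proposition \ref{laplace}, we can start this iteration at $\ell_0=\la^{\kappa/8}$ with $f=0$ and $\ep=o(1)$. We obtain a single $f$ such that, for every $\ell\ge\ell_0$, tori with sides in $[\ell,2\ell]$ are $(e^{-3\ell/\ell_0},f)$-regular. For $\ell$ as in the statement, tori with sides in $[\ell,2\ell^K]$ are thus $(e^{-2\sqrt\ell},f)$-regular.

Finally, let $t=\ell$ or $2\ell$, and apply \eqref{trace} to $\Lambda\times t\ZZ$ with the rectangular face $a\times t$. The low levels of this face have momentum zero. So the estimate for $\cZ_+$ is the same as for $x=0$. The function $\cZ_-$ is at most its value at $x=0$. Now apply \eqref{pure} to $\Lambda$. The even level is the lower one because $\cZ_-(t)>0$ for all $t$.
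\end{proof}

\begin{pro}\label{initial}
If $\kappa$ is small, then \eqref{gapformula} holds with $\tau=\tau_0\la+\tau_1$ as $\la\to\infty$, uniformly for $\la^{\kappa/2}\le L\le\la^\kappa$ and $1/2\le y\le2$.
\end{pro}

\begin{proof}
We work with $H_N$ for large $N$. By Propositions \ref{laplace} and \ref{bulk}, $TE_1=o(1)$ for the heights $T\ge L$ allowed in Proposition \ref{laplace}. Put $H=H_N-E_1$. Divide time into blocks of length $b=L^3$, and give each block the sign of the mean of $\phi$ over it. Let $B$ be the Feynman--Kac operator of two consecutive blocks, restricted to the event that their signs differ. It is self-adjoint by time reversal.

The number $\tr B^2$ is at most the partition function of period $4b$, restricted to the event that the four signs are not all equal. We apply Proposition \ref{eff}. If $S(k_\xi)<A(2\tau_0-e^{-cb})$, then Lemma \ref{classical} (2) and Proposition \ref{eff} (3) bound the conditional probability of this event by $\exp(D^C-c\la bA)$. Integrating over $\xi$, we get
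\[
\|B\|_{HS}\le\beta:=\exp(-\la\tau_0A+L^{C_2}),
\]
where $C_2\ge3$ does not depend on $\kappa$.

On an antiperiodic circle of length $T=nb$, $n\ge4$, the number of sign changes is odd. If it is not one, there are two changes in disjoint pairs of blocks. By translation invariance and Proposition \ref{bulk},
\begin{align*}
\tr\sigma e^{-TH}&=n\tr(\sigma Be^{-(T-2b)H})+O(n^3\beta^2)\\
&=n(B_{11}-e^{-(T-2b)\cG}B_{22})+O(n\beta e^{-T/2L}+n^3\beta^2),
\end{align*}
where $B_{ii}$ are the diagonal elements in the two lowest states. The left side also equals $1-e^{-T\cG}+O(e^{-T/L})$. Take $T\approx\la^2$. We obtain first $\cG\le C\beta$, and then $\cG=(B_{11}-B_{22})/b+O(\la^6\beta^2)$. Next take $T\approx L^{C_2+2}$. We obtain
\[
T^{-1}\tr\sigma e^{-TH}=\cG+O(\beta e^{-T/2L}+\la^6\beta^2).
\]
For small $\kappa$, Proposition \ref{laplace} applies to the left side, and the error is negligible compared with it.
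\end{proof}

\section{Proof of Theorem \ref{rigid}}

We write $s=\log L^2$. For $\pp=(\om,\om')=(x+iy,x'+iy')\in\HH^2$, put
\[
q=e^{2\pi i\om},\qquad q'=e^{2\pi i\om'},\qquad\yy=\frac{\om+\om'}{2i}.
\]
We identify $\om\in\HH$ with the \emph{real point} $(\om,-\bar\om)$, where $\yy=y$. A holomorphic function on $\HH^2$ is determined by its values at real points. For $\gamma\in SL_2(\ZZ)$ with bottom row $(c,d)$, put $\gamma\pp=(\gamma\om,-\gamma(-\om'))$ and $J=(c\om+d)(d-c\om')$. Then $\yy(\gamma\pp)=\yy(\pp)/J$. By (F2), the function $u=F/F_0-1$ satisfies
\begin{equation}\label{cross}
u(s,\pp)=u(s+\log J,\gamma\pp)\qquad\text{at real points}.
\end{equation}
Translating $s$, or multiplying $F$ by $e^{\beta L^2y}$, gives another modular family.

\subsection{Analytic continuation}

\begin{lem}\label{spec}
Suppose that $F(L,i)\le e^{C_1}$ for all $L\le1$, where $C_1>0$. Then $|j_n|\le\ep_n+C(1+L^2)$. The series $F(L,\pp)=\sum_nq^{(\ep_n+j_n)/2}q'^{(\ep_n-j_n)/2}$ converges absolutely on $\HH^2$, and $|F(L,\pp)|\le C_\pp e^{CL^2\Re\yy}$. Here $C$ and the locally bounded function $C_\pp$ depend only on $C_1$.
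\end{lem}

\begin{proof}
We have $F(L,iy)=yF(Ly,i/y)$, and $y^{-1}\log F(L,iy)$ is non-increasing in $y$. This bounds $F(L,iy)$ by $e^{C_1y}$ if $L\le1\le y$, then by $e^{C_1/y}$ if $y,Ly\le1$, and then by $e^{C_1L^2y}$ if $L,Ly\ge1$. Thus
\begin{equation}\label{growth}
F(L,iy)\le\exp C_1(y+y^{-1}+L^2y).
\end{equation}
The function $\Phi(\om)=\int_0^\infty F(L,\om)e^{-2C_1L^2y}dL$ is invariant under $SL_2(\ZZ)$. It has the form $\int q^hq'^{h'}d\nu(h,h')$, where $\nu\ge0$ and $h-h'\in\ZZ$.

The function $\Phi$ extends holomorphically along vertical geodesics, with locally uniform bounds. By invariance, it does so along the geodesics which end at $-1$. These two foliations are transversal at $i$. Bernstein's theorem says that a function of two real variables is real analytic if it extends in each variable separately, with a uniform bound, to a fixed complex neighborhood (see \cite{siciak}). So $\Phi$ is analytic near $i$. Its Fourier coefficients in $x$ are non-negative, so its Fourier series at $y=1$ converges in a strip.

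The set of $(y,y')$ where $\int e^{-2\pi(hy+h'y')}d\nu$ is finite is convex and contains the diagonal. So, for every $\bar y$, the Fourier series at height $\bar y$ converges in a maximal symmetric strip $|\Im x|<w$ with $w>0$. Suppose that $w<\bar y$. By Pringsheim's theorem, one of $x=\pm iw$ is singular. Consider the points $(iy,iy')$ with $y+y'=2\bar y$ and $|y-y'|\le2w$. Their images under $\om\mapsto-1/(\om+1)$ have heights $y/(1+y^2)$ and $y'/(1+y'^2)$. These have a smaller sum, and a ratio closer to $1$. So they lie in the open triangle with vertices $(0,0)$ and $(\bar y\pm w,\bar y\mp w)$, where the integral converges. Invariance continues $\Phi$ through $x=\pm iw$, a contradiction.

Hence the integral converges on $\HH^2$. The same transformation gives $\Phi(iy,i/y)\le\Phi(iy/(1+y^2))\le e^{Cy}$ for $y\ge1$. Therefore $h\ge-C$ on the support of $\nu$, and likewise $h'\ge-C$. This is the bound on $j_n$ for almost every $L$, and hence for every $L$ by continuity. The remaining statements follow from it and \eqref{growth}.
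\end{proof}

Fix a small absolute constant $y_0>0$, as required in Lemmas \ref{geom} and \ref{linear}. Define
\begin{align*}
\Omega&=\{\pp:\min(\sqrt{yy'},8y,8y')>y_0\},\\
\cD&=\{\pp:y_0<\sqrt{yy'}<2y_0,\ \tfrac1{64}<y/y'<64,\ |x|,|x'|<3\}\subset\Omega,\\
\cB&=\{\om\in\HH:0\le x\le1,\ y_0/64\le y\le y_0/32\}.
\end{align*}
The next lemma moves points of $\cD$ into the interior of $\Omega$ and to a smaller scale.

\begin{lem}\label{geom}
There are $c>0$ and a compact set $\Omega_0\subset\Omega$ with the following property. For each $\pp\in\cD$ and each sign, there are $\pp_1,\pp_2\in\cD\cap(\pp+\ZZ^2)$ with $\yy(\pp_1)\ne\yy(\pp_2)$, and $\gamma_1,\gamma_2$ in a fixed finite set, such that
\[
\gamma_i\pp_i\in\Omega_0,\qquad|J_i|\le e^{-c},\qquad\pm\arg J_i\ge c.
\]
\end{lem}

\begin{proof}
By symmetry we may take the minus sign and $y'\le y$. If the bottom row of $\gamma$ is $(n,-k)$, then $J=-\alpha\alpha'$, where $\alpha=n\om-k$ and $\alpha'=n\om'+k$. The new heights are $y/|\alpha|^2$ and $y'/|\alpha'|^2$.

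First let $y=y'=0$ and $x,x'\in[0,1)$. We find two translates with different values of $\om+\om'$, and a row for each, such that
\[
0\le\alpha\le2,\qquad0\le\alpha'<1,\qquad\alpha\alpha'<1,\qquad(\alpha,\alpha')\ne(0,0).
\]
If $x=x'=0$, take $(1,0)$ and $(2,0)$. If $0<x+x'\le1$, take $(x,x')$ and $(x+1,x')$. In both cases use the row $(1,0)$. If $x+x'>1$, take $(x,x')$ with this row, and take $(x,x'-1)$ with the fraction $k/n$ of least denominator in the interval $(1-x',x)$. The two Farey parents of $k/n$ lie outside the interval, so $0<\alpha,\alpha'<1$.

For nearby real parts, and for small heights with ratio in $[\frac1{64},64]$, we then have $|\alpha|^2\le5$, $|\alpha'|,|J|\le e^{-c}$ and $\Im(\alpha\alpha')>0$. Finitely many such neighborhoods cover $(\RR/\ZZ)^2$. Since $y\ge y_0$, the new first height is at least $y_0/5$. The second height and the product of the heights increase by a fixed factor.
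\end{proof}

\subsection{Linearization}

Assume that $F$ is $\ep$-close at all $s\le0$. Write the lowest of the numbers $\ep_n(s)$ as $-\frac1{12}+\delta(s)$. Put $\hat F=e^{2\pi\yy\delta}F$ and
\[
m_1(s)=\|\hat F-F_0\|_{L^2(\cD)},\qquad m(s)=m_1(s)+\|\hat F-F_0\|_{L^1(\cB)}.
\]
These quantities do not change when $F$ is multiplied by $e^{\beta L^2y}$.

\begin{lem}\label{expand}
We have $\sup_{s\le0}m(s)\to0$ as $\ep\to0$. There is $\theta>0$ such that the following hold for small $\ep$ and $s,s'\le0$.

\noindent$(1)$ $|\hat F-F_0|\le Cm_1$ on each compact subset of $\Omega$.

\noindent$(2)$ $\hat F/F_0-1=\yy\,\hat a+\yy^2\,\hat b+O(m^{1+\theta})$ on each compact subset of $\bar\Omega$. Here $\hat a,\hat b$ are Laurent series in $q,q'$ without constant term. Any given coefficient with a negative exponent vanishes when $\ep$ is small enough.

\noindent$(3)$ $|\delta(s)-e^{s-s'}\delta(s')|\le C(m(s)+m(s'))$ for $|s-s'|\le2$.
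\end{lem}

\begin{proof}
Let $\beta(L)$ be as in the definition of closeness. Applying (F2) to rectangles, we get $|\beta(L)/L^2-\beta(L')/L'^2|\le C\ep/L^2$ for $L/2\le L'\le L$. So we may normalize $\beta=0$ at the scale under consideration, and then $|\beta|\le C\ep$ at all smaller scales. Thus Lemma \ref{spec} applies with uniform constants. By Montel's theorem, $F\to F_0$ on $\HH^2$ as $\ep\to0$. By the continuity theorem for Laplace transforms, the levels converge with their multiplicities. Hence $m\to0$.

Write $\ep_n-\min_k\ep_k=N+N'+\delta_n$ and $j_n=N-N'$, where $\nu=(N,N')\in\ZZ^2$ and $-1<\delta_n\le1$. We say that $n$ belongs to the cell $\nu$. By Lemma \ref{spec}, only cells with $N,N'\ge-C$ occur. Put $d_\nu=p(N)p(N')$, which is zero if an index is negative, and
\[
c_\nu=\#\{n\in\nu\}-d_\nu,\quad a_\nu=\sum_{n\in\nu}\delta_n,\quad b_\nu=\sum_{n\in\nu}\delta_n^2,\quad\varkappa_\nu=|c_\nu|+|a_\nu|+b_\nu.
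\]
Let $\|\nu\|$ be the minimum of $2\pi(Ny+N'y')$ on the arc $yy'=y_0^2$, $\frac1{64}\le y/y'\le64$. Lemma \ref{spec} gives $\varkappa_\nu\le C_\zeta e^{\zeta\|\nu\|}$ for every $\zeta>0$.

The part of $(qq')^{1/24}(\hat F-F_0)$ with $j=N-N'$ is a Fourier coefficient along $(\om+t,\om'-t)$. It equals $q^Nq'^{N'}f_\nu(\yy)$, where
\[
f_\nu(\yy)=\sum_ke^{-4\pi k\yy}\Big(\sum_{n\in\nu+(k,k)}e^{-2\pi\yy\delta_n}-d_{\nu+(k,k)}\Big).
\]
For $\bar y$ in a compact subset of $(0,\infty)$, we claim that
\begin{equation}\label{coef}
\varkappa_\nu\le C\sup_{|t|\le1}|f_\nu(\bar y+it)|.
\end{equation}
Indeed, $\Re(f_\nu(\bar y)-f_\nu(\bar y+i/2))$ is a sum of non-negative terms with factors $1-\cos\pi\delta_n$. So it controls $\sum_ke^{-4\pi k\bar y}b_{\nu+(k,k)}$. By Taylor's formula, the right side of \eqref{coef} then controls $\sum_ke^{-4\pi k\yy}(c-2\pi\yy a)_{\nu+(k,k)}$. The difference of this sum at $\yy$ and $\yy+i/2$ isolates the $a$-terms. Integrating over a period gives $a_\nu$, and then $c_\nu$.

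By \eqref{coef} and Cauchy estimates inside $\cD$,
\begin{equation}\label{coef2}
\varkappa_\nu\le C_\zeta\,m_1e^{(1+\zeta)\|\nu\|}\qquad(\zeta>0).
\end{equation}
On a compact subset of $\Omega$ we have $|q^Nq'^{N'}|\le Ce^{-(1+c)\|\nu\|}$, and (1) follows. Statement (3) follows from (1) and \eqref{cross} at $\om=ie^{(s'-s)/2}$.

For (2) we need the following improvement, for some small $\theta_0>0$:
\begin{equation}\label{gain}
\varkappa_\nu\le Cm^{\theta_0}\qquad\text{if }\|\nu\|\le(1+\theta_0)\log(1/m).
\end{equation}
For such $\nu$, consider $f_\nu$ on the rectangle $y_0/128\le\Re\yy\le y_0/2$, $|\Im\yy|\le2$. There $|f_\nu|\le Cm^{-3\theta_0}$. For the terms $k\ge0$ this follows from the subexponential bound on $\varkappa$. For $k<0$ it follows from \eqref{coef2} and $\|\nu+(k,k)\|\le\|\nu\|-4\pi|k|y_0$.

All derivatives of $\hat F$ are bounded on $\cB$. By interpolation, $|\hat F-F_0|\le Cm^{3/4}$ there. Since $\|\nu\|\ge2\pi(N+N')y_0/8-C$, we get $|f_\nu|\le Cm^{3/4}e^{\|\nu\|/4}\le Cm^{1/4}$ on the segment $[y_0/64,y_0/32]$. The two-constants theorem gives $|f_\nu|\le Cm^{c-3\theta_0}$ for $\Re\yy=y_0/4$, $|\Im\yy|\le1$, where $c>0$ does not depend on $\theta_0$. With \eqref{coef} and $\theta_0\le c/4$, this proves \eqref{gain}.

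Now expand $e^{-2\pi\yy\delta_n}$ to second order. On compact subsets of $\bar\Omega$, the error, including the $c$-terms, is at most
\[
C\sum_\nu e^{-\|\nu\|}\Big(|c_\nu|+\sum_{n\in\nu}|\delta_n|^3\Big).
\]
In the range of \eqref{gain}, the integer $c_\nu$ vanishes, and $\sum|\delta_n|^3\le Cm^{\theta_0/2}\varkappa_\nu$. We use \eqref{coef2} in this range, and the subexponential bound outside it. The error is $O(m^{1+\theta_0/4})$. The statements on coefficients follow from the convergence of the levels. Note that the cell $(0,0)$ contains only the lowest level, for which $\delta_n=0$.
\end{proof}

\begin{lem}\label{linear}
Let $v(z,\pp)=a+\yy b$ be holomorphic on $\CC\times\Omega$, where $a,b$ are power series in $q,q'$ and $b$ has no constant term. Suppose that $v(z,\pp)=v(z+\log J,\gamma\pp)$ whenever $\pp,\gamma\pp\in\Omega$. Suppose also that $v=O(e^{-5\Re z/4})$ as $\Re z\to-\infty$ in horizontal strips. Then $v$ is constant.
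\end{lem}

\begin{proof}
Let $T_1,T_2$ be the substitutions
\[
(z,\om)\mapsto(z,\om+1),\qquad(z,\om)\mapsto\Big(z+\log(1-\om),\frac\om{1-\om}\Big).
\]
Let $T_1',T_2'$ be the same substitutions in $(z,\om')$; they commute with $T_1,T_2$. We have $T_1T_2T_1=T_2T_1T_2=:\mathsf S$. This is the substitution $(z+\log(-\om),-1/\om)$, and $\mathsf S^2$ is $z\mapsto z-\pi i$. Only a fixed finite list of words will be needed below. We choose $y_0$ so small that all of them can be applied near $\pp=(i,i)$, and we extend the resulting identities analytically.

The assumptions give $T_iv=T_i'v$ and $(T_1-1)^2v=0$. Any word in the $T_i$, applied to $v$, can be replaced by a word in the $T_i'$. Hence $v$ is annihilated by the two-sided ideal generated by $(T_1-1)^2$. In the quotient algebra, $t_i=T_i-1$ satisfy $t_i^2=0$ and $t_1+t_1t_2t_1=t_2+t_2t_1t_2$. So this algebra is spanned by $1,t_1,t_2,t_1t_2,t_2t_1,t_1t_2t_1$. It maps onto $\CC[t]/(t^2)\oplus M_2(\CC)$ by
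\[
T_1\mapsto\Big(1+t,\begin{pmatrix}1&1\\0&1\end{pmatrix}\Big),\qquad
T_2\mapsto\Big(1+t,\begin{pmatrix}1&0\\-1&1\end{pmatrix}\Big),
\]
and is therefore isomorphic to it. The image of $\mathsf S^2$ is $(1+6t,-1)$, so $(\mathsf S^2-1)^2(\mathsf S^2+1)v=0$.

It follows that $v=\sum_{h\in\ZZ}e^{-hz}(v_h+zv_h')$, with $v_h'=0$ for odd $h$. Each term is an average of imaginary translates of $v$, so it satisfies the assumptions. The growth bound gives $h\le1$. We may thus assume that $v$ is a single term. Put $f=(T_1-1)v=b/2i$.

Let $h$ be even. Then only the first summand of the algebra acts, and $f$ is fixed by $T_1$ and $T_2$. So $f$ is a holomorphic modular form of weight $h\le0$ in $\om$, and does not depend on $\om$. The same holds for $\om'$. Since $b$ has no constant term, $f=0$. Then $v$ itself is fixed by $T_1,T_2$. By the same argument it is constant, and it is zero unless $h=0$.

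Let $h$ be odd. Then only $M_2(\CC)$ acts, and $\tilde f=\mathsf Sf$ satisfies $T_1\tilde f=\tilde f-f$ and $\mathsf S\tilde f=-f$. Writing $\tilde f$ by means of the $T_i'$, we see that it is $O(|\om|)$ as $\Im\om\to\infty$. Hence $k=\tilde f+\om f$ is a holomorphic modular form of weight $h-1\le0$ in $\om$. So $k$ does not depend on $\om$, it vanishes if $h<1$, and
\[
f(-1/\om)=\om^{h+1}f(\om)-k\om^h.
\]
If $h<1$, then $f$ does not depend on $\om$. If $h=1$, then $f$ is a multiple of the Eisenstein series of weight two, because there is no modular form of that weight. In both cases $f=f|_{q=0}\,e(\om)$ for a fixed function $e$. By symmetry, $f=f|_{q=q'=0}\,e(\om)e(\om')=0$. Then $v$ is annihilated by the ideal generated by $T_1-1$, which is all of $M_2(\CC)$. So $v=0$.
\end{proof}

\subsection{Completion of the proof}

Suppose that $m=0$ almost everywhere near $-\infty$. By Lemma \ref{expand} (3) and continuity, $F=e^{-\beta L^2y}F_0$ for small $L$. By (F2) this holds for every $L$ when $|\om|$ is small, and hence for all $\om$. So, if the theorem is false, there is a sequence of families with $\ep\to0$, for none of which $m$ vanishes near $-\infty$. We suppress the index, and $o(1)$ refers to this sequence.

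\smallskip\noindent\emph{Step 1. Choice of a scale.}
Put $m=1$ for $s>0$, and $I_k=(k-1,k)$. For each family, let $\sigma$ be the supremum of the $\sigma'\ge0$ such that $\|m\|_{L^2(I_k)}=O(e^{\sigma'k})$ as $k\to-\infty$. Put $\mu_k=\|e^{-\sigma s}m\|_{L^2(I_k)}$. If $\sigma<\infty$, take $k_0\to-\infty$ with $\log\mu_{k_0}=o(|k_0|)$. A maximizer of $\mu_ke^{-|k-k_0|/4}$ then tends to $-\infty$. If $\sigma=\infty$, replace $\sigma$ by a large finite number. A maximizer of $\mu_k$ tends to $-\infty$ as this number grows.

We translate the maximizer to $0$. Then Lemma \ref{expand} holds for $s\le s_*$, where $s_*\to\infty$, and
\[
\mu_k\le\mu e^{|k|/4}\quad(k\in\ZZ),\qquad\mu:=\mu_0>0.
\]
Put $M=\min(1,m+|\delta|)$, so that $M=1$ for $s>s_*$. We are free to add a multiple of $e^s$ to $\delta$. After passing to a subsequence, one of the following cases occurs.

\emph{Case A: $\sigma\to\infty$.} By Lemma \ref{expand} (3), we can normalize $\delta$ so that $|\delta(s)|\le C\sum_{i\ge0}e^im(s-i)$ almost everywhere. Put $w(s)=e^{-\sigma s}/\cosh(s/3)$ and $\sigma_*=\sigma$.

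\emph{Case B: $\sigma$ is bounded.} We normalize $\delta$ by $\int_{I_0}e^{-s}\delta\,ds=0$. Put $w(s)=e^{s/3}(1+e^{s/3})^{-n}$ with a large fixed $n$, and $\sigma_*=0$.

In both cases Lemma \ref{expand} (3) gives
\begin{equation}\label{peak}
\|wM\|_{L^2(I_k)}\le C\mu e^{-|k|/12},\qquad\|wm\|_{L^2(I_0)}\ge c\mu.
\end{equation}
It also gives $|\delta(s)|=o(1)(1+e^s)$ for $s\le s_*$, since this holds at some point of $I_0$.

\smallskip\noindent\emph{Step 2. Cut-off at large scales.}
Choose $R\to\infty$ so slowly that $\sup_{s\le R}M\to0$. Apply Lemma \ref{spec} with $s=R$ as the unit scale. For a fixed $C_0$, the function
\[
U(s,\pp)=u(s,\pp)\exp(-C_0e^{s-R}\yy)
\]
is bounded in $s\in\RR$, locally uniformly in $\pp$. It satisfies \eqref{cross}. By Lemma \ref{expand}, we have
\begin{equation}\label{U}
U=O(M),\qquad U=\yy a+\yy^2b+O(\zeta M),\qquad\zeta(s)=\min(1,M^\theta+e^{s-R}),
\end{equation}
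both in $L^2(\cD)$ and uniformly on compact subsets of $\Omega$. Here $(a,b)=(\hat a-2\pi\delta,\hat b)$ for $s\le R$, and $(a,b)=0$ for $s>R$. By \eqref{peak}, $\|w\zeta M\|_2=o(\mu)$.

The function $a$ can be recovered from $\yy a+\yy^2b$ at two integer translates, and its constant term is $-2\pi\delta$. Hence, for $s\le0$,
\begin{equation}\label{recover}
m_1+|\delta|\le C\|U\|_{L^2(\cD)}+o(M),\qquad m\le C(m_1+|\delta|+\|U\|_{L^1(\cB)}).
\end{equation}

\smallskip\noindent\emph{Step 3. The main estimate.}
Let $\varphi$ be holomorphic in $|\Im z|<\pi/2$, with Gaussian decay. Then $\int\varphi(s+\log\yy)U(s,\pp)ds$ is holomorphic in $\pp$. It is invariant under $SL_2(\ZZ)$ at real points, and hence everywhere. Put $\hat U(t,\pp)=\int e^{-its}w(s)U(s,\pp)ds$. Inserting a Gaussian factor and then removing it, we obtain, for $\pp,\gamma\pp\in\Omega$,
\begin{equation}\label{fourier}
\hat U(t,\pp)=e^{it\log J}\int e^{-its}w(s-\log J)U(s,\gamma\pp)ds.
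\end{equation}
Let $\pp\in\cD$, and apply Lemma \ref{geom} with the sign of $t$. By \eqref{U}, $U(s,\pp)$ is a linear combination of $U(s,\pp_1)$ and $U(s,\pp_2)$ with bounded coefficients independent of $s$, up to the errors at these three points. We have $|e^{it\log J_i}|\le e^{-c|t|}$ and $|w(s-\log J_i)|\le Ce^{-c\sigma_*}w(s)$. Therefore $\hat U=U_1+U_2$, where
\begin{equation}\label{mainest}
|U_1(t,\pp)|\le Ce^{-c|t|}\sum_{i=1,2}\Big|\int e^{-its}w(s-\log J_i)U(s,\gamma_i\pp_i)ds\Big|\le C\mu e^{-c|t|-c\sigma_*},
\end{equation}
and $\|U_2\|_{L^2(\RR\times\cD)}=o(\mu)$ by Plancherel's theorem.

\smallskip\noindent\emph{Step 4. Case A.}
By \eqref{mainest}, $\|wU\|_{L^2(\RR\times\cD)}=o(\mu)$. Each $\om\in\cB$ is mapped into a fixed compact part of the fundamental domain, with $c\le J\le1/2$. So \eqref{cross} gives $\|wU(\cdot,\om)\|_2\le C2^{-\sigma}\mu=o(\mu)$. Now \eqref{recover} contradicts \eqref{peak}.

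\smallskip\noindent\emph{Step 5. Case B.}
A subsequence of $U/\mu$ converges weakly in $L^2_{\rm loc}(\RR\times\Omega)$. By Cauchy estimates, the convergence also holds weakly in $s$ at each $\pp$. By \eqref{U} and Lemma \ref{expand} (2), the limit is $u_\infty=\yy a_\infty+\yy^2b_\infty$. Here $a_\infty,b_\infty$ are power series in $q,q'$, and $b_\infty$ has no constant term. Put
\[
v(z,\pp)=\frac1{e^z\yy}\int e^{-(s-z)^2}u_\infty(s,\pp)ds.
\]
The identity \eqref{fourier}, with $t=0$ and a Gaussian in place of $w$, passes to the limit and gives the invariance of $v$. The growth bound follows from \eqref{peak}. By Lemma \ref{linear}, $v$ is constant. So $u_\infty$ is a multiple of $e^s\yy$, and the normalization of $\delta$ gives $u_\infty=0$.

The integrals in \eqref{mainest} are therefore $o(\mu)$ for each $(t,\pp)$. Dominated convergence gives $\|wU\|_{L^2(\RR\times\cD)}=o(\mu)$. By \eqref{recover}, $w(m_1+|\delta|)=o(\mu)$ in $L^2(-\infty,0)$. By Lemma \ref{expand} (1) and \eqref{cross}, the same holds for $wU(\cdot,\om)$, uniformly in $\om\in\cB$. Again \eqref{recover} contradicts \eqref{peak}. This proves Theorem \ref{rigid}.\qed

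\section{Proof of Theorem \ref{main1} and Theorem \ref{main2}}

Fix $\kappa$ as in Proposition \ref{initial}. We say that $L$ is \emph{$\ep$-good} if there is $\tau_L\in[\la,2\la]$ such that
\[
\Big|\sqrt{\frac{\pi y}{2\tau_L}}\,e^{\tau_LL^2y}\cG(L,\om)-F_0(\om)\Big|\le\ep\qquad(1/2\le y\le2).
\]
If $L$ and $L'\in[L/2,L]$ are $\ep$-good, the rectangle $L\times L'$ shows that $|\tau_L-\tau_{L'}|\le C\ep/L^2$. Hence, if all lengths in $[L',L]$ are $\ep$-good,
\begin{equation}\label{tau}
|\tau_L-\tau_{L'}|\le C\ep/L'^2.
\end{equation}

\begin{lem}\label{limit}
Consider a sequence of triples $(\la,\ell,T)$ with $\la$ large, $\ell/\la^{\kappa/2}\to\infty$ and $\la\ell^4\le T\le\ell^K$, where $K$ is fixed. Suppose that all lengths in $[\la^{\kappa/2},\ell]$ are $\ep_0$-good, and put $\tau=\tau_\ell$. Then, along a subsequence,
\[
F_\ell(L,\om):=\sqrt{\frac{\pi y}{2\tau}}\,e^{\tau\ell^2L^2y}\cG(\ell L,\om)\longrightarrow e^{-\beta L^2y}F_0(\om)
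\]
locally uniformly, for some $\beta$. Moreover, with $a=\ell L$,
\begin{equation}\label{count}
F_\ell(L,\om)=\sum_{n:\,p_n=0}e^{-ya(M_n-\tau a)+2\pi ixj_n}+o(1).
\end{equation}
Here $M_n+faT$ are the levels of $a\ZZ\times T\ZZ$, antiperiodic in the second direction, and $(2\pi j_n/a,p_n)$ are their momenta.
\end{lem}

\begin{proof}
Below, $a/\ell$ and $b/\ell$ range over compact subsets of $(0,\infty)$. Let $\Gamma$ be generated by
\[
e_1=(a,0,0),\qquad e_2=(ax,b,z),\qquad e_3=(0,0,T),
\]
with $\chi=(+,+,-)$. Put $Z(a,b,x,z)=\frac12e^{fabT}\cZ(\Gamma,\chi)$. The face $(e_1,e_3)$ gives
\begin{equation}\label{ch1}
Z=\frac12\sum_ne^{-bM_n+2\pi ixj_n+izp_n},\qquad p_n\in\frac\pi T\ZZ.
\end{equation}
Put $b_z=\sqrt{b^2+z^2}$. The face $(e_1,e_2)$ has modulus $x+ib_z/a$ and height $Tb/b_z$. For $|z|\le4b$, Proposition \ref{bulk} gives
\begin{equation}\label{ch2}
Z=\frac{Tb}{2b_z}\,\cG(a,x+ib_z/a)(1+o(1))+O(e^{-T/\ell}).
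\end{equation}

The function $\psi(a,b)=\log Z(a,b,0,0)+\tau ab$ is symmetric and separately convex. By goodness, \eqref{tau} and \eqref{ch2}, $|\psi|\le C\log T$ when $a=b\le\ell$. The upper bound extends to all $a,b$ by \eqref{mono}, and the lower bound then extends by convexity. In particular, the error $e^{-T/\ell}$ is negligible. Apply Jensen's inequality to the probability weights proportional to $e^{-bM_n}$. It bounds the mean of $|M_n-\tau a|$ by $C\ell^{-1}\log T$. Thus
\begin{equation}\label{slow}
|\partial_b(e^{\tau ab}Z(a,b,x,0))|\le C\ell^{-1}(\log T)e^{\psi(a,b)}.
\end{equation}

We now integrate over $z\in[-T,T]$. For $|z|\le\ell^{1/4}$, \eqref{ch2} and \eqref{slow} give
\[
e^{\tau ab}Z(a,b,x,z)=e^{-\tau a(b_z-b)}\big(e^{\tau ab}Z(a,b,x,0)+o(e^{\psi(a,b)})\big).
\]
The integral of the first factor is $\sqrt{2\pi b/(\tau a)}\,(1+o(1))$. For $\ell^{1/4}\le|z|\le4b$, the left side is at most $T^Ce^{-c\sqrt\ell}$.

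Let $4b\le z\le T$; negative $z$ is symmetric. Put $k=\lfloor T/z\rfloor$ and $T'=|(kb,T-kz)|$, so that $b\le T'\le3T/4$. The face $(e_1,e_3-ke_2)$ has height $bT/T'$. By \eqref{mono}, we may remove the shift and reduce the height to $b$, raising the result to the power $T/T'$. The new torus has the rectangular face $a\times b$, with a twisted generator of height $T'$. By Proposition \ref{bulk},
\[
2Z\le\big(CT\cG(a,ib/a)+e^{-cT'/\sqrt\ell}\big)^{T/T'}\le(T^Ce^{-\tau ab})^{4/3}+e^{-T/\ell}.
\]
This is also negligible. By \eqref{ch1}, $T^{-1}\int_{-T}^TZ\,dz$ is the sum over $p_n=0$, without the factor $\frac12$. Using \eqref{ch2} at $z=0$, we obtain \eqref{count} with the error $o(F_\ell(L,iy))$.

The function $F_\ell$ satisfies (F2) exactly. By \eqref{tau}, $\limsup F_\ell(L,i)\le C$ for $L\le1$. So the argument for \eqref{growth} shows that $F_\ell$ is locally bounded, and \eqref{count} follows.

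By \eqref{count}, $F_\ell$ is asymptotically equicontinuous in $y$, at fixed $L$ and $x$. By (F2), this holds for each choice of the first basis vector. Three distinct primitive directions give three independent directions in the space of Gram matrices. Hence a subsequence converges locally uniformly to a continuous function $F$. The continuity theorems for Laplace and Fourier transforms show that the counting measures in \eqref{count} converge to a counting measure which represents $F$. So $F$ is a modular family. It is $\ep_0$-close at all $L\le1$, by goodness and \eqref{tau}. Theorem \ref{rigid} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{main1}$]
We first show that, for large $\la$, every $L\ge\la^{\kappa/2}$ is $\ep_0$-good. By Proposition \ref{initial}, this holds for $L\le\la^\kappa$, with $\tau_L=\tau_0\la+\tau_1$. If the claim fails, there are $\la\to\infty$ and $\ell\ge\la^\kappa/2$ such that all lengths in $[\la^{\kappa/2},\ell]$ are $\ep_0$-good, but some length in $[\ell,2\ell]$ is not. By \eqref{tau}, $\tau_\ell=\tau_0\la+O(1)$. By Lemma \ref{limit}, along a subsequence all lengths in $[\ell,2\ell]$ are $o(1)$-good, with tension $\tau_\ell+\beta/\ell^2$. This is a contradiction.

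Lemma \ref{limit} now applies to every sequence with $\ell\to\infty$ and $\la_0\le\la\le\ell^{1/\kappa}$. So $\ell$ is $o(1)$-good, uniformly in this range. By \eqref{tau}, the corresponding $\tau_\ell$ converge, for each $\la$, to a limit $\tau(\la)$, and $\tau_\ell-\tau(\la)=o(\ell^{-2})$ uniformly. With this choice $\beta=0$ in Lemma \ref{limit}, which proves \eqref{gapformula}. Finally, \eqref{tau} with $L'=\la^{\kappa/2}$ gives the expansion of $\tau(\la)$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{main2}$]
By \eqref{gapformula} and \eqref{count}, the transform of the counting measure of the points
\[
\Big(\frac L{2\pi}(M_n-\tau L),\ j_n\Big),\qquad p_n=0,
\]
converges on $\HH$ to
\[
F_0(\om)=\sum_{n,n'\ge0}p(n)p(n')e^{-2\pi y(n+n'-1/12)+2\pi ix(n-n')}.
\]
The continuity theorems give convergence of the points, with multiplicities. By Proposition \ref{bulk}, the lowest periodic level is $fLT+o(1/L)$.
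\end{proof}

\section{Appendix}

We prove Propositions \ref{Z} and \ref{eff}. It suffices to obtain estimates uniform in $N'<\infty$. Indeed, for fixed $N$, $V_\rho$ is bounded below uniformly in $N'$, and it converges in $L^2(\mu)$ as $N'\to\infty$.

\subsection{The variational formula}

For $j\ge1$, let $\Pi_j$ be the projection onto $2^j\le|p|_\infty<2^{j+1}$. We write $Z_j$, $Z_{<j}$, $Z_{\le j}$ for the corresponding parts of a function $Z$. The operators $\Pi_{\le j}$ are products of half-space multipliers, so they are uniformly bounded on $L^4$. Put $\|Z\|_{(s)}=\|G^{-s/2}Z\|_2$.

Let $J_t=\rho G^{1/2}\Pi_j$ for $j\le t<j+1$, and $I(u)=\int_1^\infty J_tu_tdt$. For a cylindrical Brownian motion $\mathsf b$, let $W_t=\int_1^tJ\,d\mathsf b$ and $W=W_\infty$. Let $\WW_t^n$ and $\WW^n$ be their Wick powers with respect to their own variances. Let $G_W$ be the covariance of $W$, and $r_\rho=G_W(0)-G_\rho(0)$.

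Conditionally on $\Pi_0\phi=\varphi$, the cut-off field is $\varphi+W$. The Bou\'e--Dupuis formula \cite{bd,hw} states that
\[
\mathcal V_\rho(\varphi):=-\log\EE e^{-V_\rho(\varphi+W)}=\inf_u\EE\Big[V_\rho(W+Z)+\frac12\|u\|^2\Big],\qquad Z=\varphi+I(u).
\]
Here $V_\rho$ is regarded as a function of the cut-off field, and $\|u\|^2=\int\|u_t\|_2^2dt$. The infimum is the same over bounded and over square integrable adapted drifts. We take it over adapted drifts with all moments.

Write $\int G_\rho^3=\sum_{j\ge0}\bar s_j$, where $\bar s_j$ is the part of the momentum integral in which the largest of the three momenta lies in the $j$-th block. Put $\alpha_j=12g^2\bar s_j$, so that $\alpha_\rho=\sum\alpha_j$. Define $Y=\int J_t^2\WW_t^3dt$, and
\[
B_j=\Pi_{<j}\Big(\int_j^{j+1}\WW_t^2J_t^2\WW_t^3dt-2\bar s_jW\Big),\qquad
M_j=\int_j^{j+1}\WW_t^2J_t^2\WW_t^2dt-\frac23\bar s_j.
\]
Here $B_j$ is a function and $M_j$ is an operator. Below, $\ep=10^{-3}$, and $Q\ge1$ denotes random variables with $\|Q\|_{L^p}\le D^{C_p}$ for all $p$, uniformly in $\rho$.

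\begin{lem}\label{stoch}
For $t\le j+1$ and $0\le s\le3/4$,
\begin{gather*}
\|W_t\|_\infty\le Q2^{j(1/2+\ep)},\qquad\|\WW_t^2\|_\infty+\|\Pi_{\le j+1}\WW^2\|_\infty\le Q2^{j(1+\ep)},\\
\|Y_j\|_\infty\le Q2^{-j(1/2-\ep)},\qquad\|B_j\|_{(-s)}\le Q2^{j(1/2-s+\ep)}.
\end{gather*}
The operator $M_j$, and multiplication by $W_{\le j}Y_j$, have norm at most $Q2^{-j/100}$ from $H^{1/4}$ to $H^{-1/4}$.
\end{lem}

\begin{proof}
We omit powers of $D$. The Fourier coefficients of $W_t$, $\WW_t^2$ and $\WW_t^3$ have variances $O(\langle p\rangle^{-2})$, $O(\langle p\rangle^{-1})$ and $O(j)$. The bounds in $L^\infty$ follow from hypercontractivity and the inequalities of Bernstein and Doob.

Let $G_t$ be the covariance of $W_t$. The Fourier coefficients of $G_t\dot G_t$ are $O(2^{-j})$. Let $s_j(p)$ be those of $G_{j+1}^3-G_j^3$. For $|p|_\infty<2^j$,
\[
|s_j(p)-\bar s_j|\le Cj2^{-j}\langle p\rangle.
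\]
To see this, note that two of the three momenta are of order $2^j$ in $\bar s_j$. Translation by $p$, and the passage from the sum to the integral, cost $O(j2^{-j}\langle p\rangle)$ for the smooth factors. The cut-offs are averages of indicators of convex sets. The integral of $\langle k\rangle^{-2}$ over the part of a boundary layer of width $\langle p\rangle$ in $|k|\le C2^j$ is $O(j\langle p\rangle)$, which gives the same bound for them. The omitted low modes contribute $O(2^{-j})$.

Now use Wick's formula. The fifth and third chaos components of $\hat B_j(p)$ have variance $O(j2^{-2j})$. The first is $2(s_j(p)-\bar s_j)\hat W(p)$. This gives the bound on $B_j$. The fourth and second chaos components of a matrix element $M_j(p,p')$ have variance $O(2^{-2j})$, and its mean is $\frac23(s_j(p)-\bar s_j)\delta_{pp'}$. The Fourier coefficients of $W_{\le j}Y_j$ have variance $O(2^{-2j})$. So both operators, compressed to the modes $|p|\le2^{j/20}$, have norm at most $Q2^{-j/4}$. On all of $L^2$ they have norm at most $Q2^{2j\ep}$. The last statement follows.
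\end{proof}

Let $\hat Z_j$ be the radial retraction of $Z_{<j}$ onto the $L^2$-ball of radius $\la2^{j/5}$. We change variables by
\[
u_t=l_t-J_t(2g\WW_t^3+6g\WW_t^2\hat Z_j)\qquad(j\le t<j+1).
\]
This is triangular in $j$, so it is a bijection of drifts. We have $Z=K-2gY$ and $K=\varphi+I(l)-R$, where $R_j=6g\int_j^{j+1}J_t^2(\WW_t^2\hat Z_j)dt$. By Lemma \ref{stoch},
\begin{equation}\label{R}
\|R_j\|_2\le Q2^{-j(4/5-\ep)}\min(1,g\|Z\|_2).
\end{equation}

\begin{lem}\label{cost}
Put $\nu=-3+3gr_\rho$ and $q_j=Z_{\le j}^2+Z_{\le j}Z_{<j}+Z_{<j}^2$. The cost of the drift is
\begin{equation}\label{costformula}
c_\rho+\EE\Big[\frac12\|l\|^2+\int\Big(\frac g2Z^4+\nu Z^2+\frac\la2-3r_\rho\Big)+2\nu\langle W,K\rangle+\cR_1+\cR_2+\cR_3\Big],
\end{equation}
where
\begin{align*}
\cR_1&=\sum_j\int(3g\WW^2K_j^2+2gW_{\le j}K_jq_j),\\
\cR_2&=-g^2\sum_j\Big(18\langle\hat Z_j,M_j\hat Z_j\rangle+12\langle B_j,K\rangle+\int(12\WW^2Y_jK_j+4W_{\le j}Y_jq_j)\Big)\\
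&\qquad+\sum_{j\ge0}\alpha_{\le j}\big(2\langle W,K_j\rangle+\|Z_j\|_2^2\big),\\
\cR_3&=\sum_j\big\langle6g\WW^2Z_j+12g^2B_j+\alpha_j(2W+Z_{<j}+\hat Z_j),\,Z_{<j}-\hat Z_j\big\rangle.
\end{align*}
We have $|c_\rho|\le gD^C$. As $N\to\infty$, $r_\rho\to r$ and $c_\rho$ converges, uniformly for bounded $D$ and independently of the axis and of $N'$.
\end{lem}

\begin{proof}
After changing the Wick constant and dropping terms of mean zero, the part of $V_\rho(W+Z)$ which depends on $Z$ is
\[
\int\Big(2g\WW^3Z+3g\WW^2Z^2+2gWZ^3+\frac g2Z^4+(\alpha_\rho+\nu)(2WZ+Z^2)\Big).
\]
Write $Z^2=\varphi^2+\sum(2Z_{<j}Z_j+Z_j^2)$ and $Z^3=\varphi^3+\sum Z_jq_j$. The Wick powers are martingales. So, in expectation, $W$ may be replaced by $W_{\le j}$ in the term $WZ_jq_j$. For the same reason, the terms $2g\WW^3Z$ and $6g\WW^2\hat Z_jZ_j$ combine with $\frac12\|u\|^2$ to give
\[
\frac12\|l\|^2-\frac12\int\|J_t(2g\WW_t^3+6g\WW_t^2\hat Z_j)\|_2^2dt.
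\]
We expand this square, and we write the counterterm as
\[
\sum_{j\ge1}\alpha_j\big(2\langle W,Z_{<j}\rangle+\|Z_{<j}\|_2^2\big)+\sum_{j\ge0}\alpha_{\le j}\big(2\langle W,Z_j\rangle+\|Z_j\|_2^2\big).
\]
Substituting $Z=K-2gY$, we obtain the terms listed. The remaining terms do not contain the drift. Their means are zero, except for
\[
-2g^2\EE\!\int\!\|J_t\WW_t^3\|_2^2dt=-3g^2|X|\!\int_X\!G_W^4,\qquad12g^3\EE\!\int\!\WW^2Y^2=36g^3|X|\!\iint_XG_W^2G_W^2G_W^2,
\]
where the last integral is the triangle integral of \eqref{HN}. Thus $c_\rho$ is the sum of these two terms and $|X|(\beta_\rho+\alpha_\rho r_\rho+\frac32gr_\rho^2)$.

We have $|G_\rho(x)|\le C/|x|$. Away from $0$, $G_\rho$ is uniformly Lipschitz, decays rapidly and converges to $G$. Hence $G_W-G_\rho$, which consists of periodic images and low modes, is uniformly Lipschitz near $0$ and converges. Near $0$ it follows that $G_W^4-G_\rho^4-4r_\rho G_\rho^3=O(|x|^{-2})$ and $G_W^2-G_\rho^2=O(|x|^{-1})$. Dominated convergence gives the assertions on $c_\rho$.
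\end{proof}

Put $x=g\|Z\|_2$. Only indices with $2^j<x^5$ occur in $\cR_3$, and $\|Z_j\|_2\le2^{-j}\|l\|+Q2^{-j(1/2-\ep)}$. Lemma \ref{stoch} therefore gives
\begin{equation}\label{rem}
\begin{gathered}
|\cR_1|\le gQ\|K\|_{(3/4)}\big(\|K\|_{(3/4)}+\|Z\|_4^2\big),\qquad|\cR_2|\le g^2Q\big(1+\|K\|_{(3/4)}^2\big),\\
|\cR_3|\le Q\big(x^{3/2}\|l\|+x^{15/4}\big).
\end{gathered}
\end{equation}
In each case the $j$-th term satisfies the bound with an additional factor $2^{-cj}$.

\subsection{Proof of Proposition \ref{Z} and Proposition \ref{eff} (1)}

Let $\cN=1+\|l\|^2+\|Z\|_4^4$. Interpolating $\varphi+I(l)$ between $L^2$ and $H^1$, and using \eqref{R}, we get $\|K\|_{(3/4)}\le Q\cN^{7/16}$. So the remainders are at most $gQ\cN^{15/16}$. By Young's inequality, the cost is at least $\frac g8\EE\cN-\la D^C$. This proves Proposition \ref{eff} (1). The drift $l=0$ has bounded cost. Hence $\EE\cN$ is bounded for nearly optimal drifts, uniformly in $\rho$, when $\la$, $D$ and $\varphi$ are bounded.

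Let $\rho'$ be a cut-off, with any axis, which equals $1$ on the support of $\rho$. Given a nearly optimal $l$ for $\rho$, use $l'=\rho l$ for $\rho'$. Then $\|l'\|\le\|l\|$, and $I(l)$ is unchanged. For $2^{j+2}\le N$, the objects $Z_{\le j}$, $Y_j$, $B_j$, $M_j$, $\alpha_j$ are also unchanged, while $\Pi_{\le j+1}\WW^2$ changes by at most $Q2^{j(1+\ep)}(2^j/N)^{1/2}$. For larger $j$ we use the geometric decay in \eqref{R} and \eqref{rem}. Thus $Z$ changes in $L^4$, and $K$ changes in $H^{3/4}$, by at most $QN^{-c}$. The cost increases by at most $o(1)\EE[Q\cN^{15/16}]=o(1)$.

So $\mathcal V_{\rho'}\le\mathcal V_\rho+o(1)$ as $N\to\infty$, uniformly in $\rho'$ and for bounded $D,\varphi$. Integrating over $\varphi$, we obtain for the cut-off partition functions
\begin{equation}\label{onesided}
\cZ_{\rho'}\ge\cZ_\rho-o(1),
\end{equation}
uniformly for bounded $D$. Hence the lower and upper limits over all cut-offs agree. The limit is finite and positive by the bounds on the cost.

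For $N'=\infty$ and the axis normal to the face, the Feynman--Kac formula gives \eqref{trace} for $H_N$. These traces converge for all $t\ge2$, $a$ and $\epsilon$. For $\epsilon=0$, the limit is maximal at $a=0$, and it is lower semicontinuous in $a$ by \eqref{onesided}. So it is continuous at $a=0$. By the continuity theorems for Laplace and Fourier transforms, the joint counting measures converge, no mass escapes to infinite momentum, and \eqref{trace} holds for $t>2$.\qed

\subsection{Proof of Proposition \ref{eff} (2) and (3)}

Put $k=k_\xi$, $v=v_\xi$, $z=\sqrt\la k$ and $\varphi=\Pi_0z$. Write $l_t=G^{-1/2}\Pi_jz+l_t'$, and put
\[
h=I(l'),\qquad n=1+\|l'\|^2+g\|h\|_4^4.
\]
For large $N$ we have $\|(1-\rho)z\|_{(1)}\le g$, and we absorb $(1-\rho)z$ into $R$. Then $K=z+h-R$ and $Z=z+h+e$, where $e=-R-2gY$. We have
\begin{gather*}
\|h\|_{(1)}\le n^{1/2},\qquad\|h\|_4\le g^{-1/4}n^{1/4},\qquad\|h\|_{(3/4)}\le D^Cg^{-1/16}n^{7/16},\\
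x\le Qg^{1/2}n^{1/4},\qquad\|R\|_{(3/4)}+\|e\|_4\le Q\min(1,g^{1/2}n^{1/4}).
\end{gather*}
Call a term \emph{negligible} if it is the sum of a term of mean zero and a term bounded by $g^{1/4}Qn^{15/16}$. We examine \eqref{costformula}.

By \eqref{rem}, $\cR_2$ and $\cR_3$ are negligible. Expand $\cR_1$ multilinearly. The terms which contain only $z$ have mean zero. The terms with two factors $z$ and one factor $h$ telescope, in expectation, to $6\int k^2Wh$. The other terms are negligible, by the multilinear form of \eqref{rem}. The largest is $g^{1/2}Q\|h\|_{(3/4)}\|h\|_4\le g^{1/4}Qn^{3/4}$. Up to negligible terms, $2\nu\langle W,K\rangle$ equals $-6\langle W,h\rangle$, and $3gr_\rho\|Z\|_2^2$ equals $3r\int k^2$.

In $\int(\frac g2Z^4-3Z^2)$ we may drop $e$. The bounds above apply directly, except to the term $\langle2gz^3-6z,e\rangle$. In this term replace $\hat Z_j$ by $z_{<j}$ in the definition of $R$. The result has mean zero. Since the retraction is $1$-Lipschitz, the error is at most $g^{1/2}Q(1+\|h+e\|_2)$.

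The terms linear in $l'$ which do not contain $W$ cancel, up to a negligible term, by the equation for $k_\xi$. Therefore the cost, plus $\frac12\|\varphi\|_{(1)}^2$, equals
\begin{equation}\label{final}
\la S(k)+r\int v+\EE\Psi(l')+O\big(g^{1/4}(D^C+\EE n)\big),
\end{equation}
where
\[
\Psi=\Psi_0+\int\Big(2\sqrt g\,kh^3+\frac g2h^4\Big),\qquad\Psi_0=\frac12\|l'\|^2+\int v(h^2+2Wh).
\]
Since $\|h\|_2^2\le\frac18\|l'\|^2$, both $\Psi$ and $\Psi_0$ have Hessian at least $\frac14$ in $l'$. Also $\Psi\ge cn-Q$.

By the Bou\'e--Dupuis formula, $\inf\EE\Psi_0=-\log\EE\exp(-\int v\WW^2)$. As $N\to\infty$, this tends to the determinant term of $\mathcal A(\xi)$. The quadratic part of $\Psi_0$ is deterministic, so the minimizer $l^*$ lies in the first chaos. Hence $\|l^*\|\le Q$. At $l^*$, the functional $\EE(\Psi-\Psi_0)$ and its derivative are $O(g^{1/2}D^C)$. By uniform convexity, $\inf\EE\Psi=\inf\EE\Psi_0+O(g^{1/2}D^C)$. Together with \eqref{final}, this proves (2).

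For (3), subtract $c\langle W+Z-z,f\rangle^2$ from the cost. This term is at most $c(Q+\|l'\|^2)$. For small $c$ it is absorbed by the lower bound on $\Psi$. So the infimum decreases by at most $D^C$.\qed

\end{document}
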